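\documentclass[10pt]{amsart}
\usepackage{amssymb}
\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\def\cE{\mathcal{E}}
\def\d{\partial}
\def\grad{\nabla}
\def\om{\omega}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Point Vortices of Both Signs and the Euler Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mean field limit from the point vortex system with circulations of both signs to the two-dimensional Euler equation, without cutoff or noise, for bounded vorticity and on every bounded time interval. The result holds on the torus, in bounded simply connected domains and, for generic circulations, in the plane. Our main result is a stability estimate on the empirical vorticity, uniform in the number $N$ of vortices, which fails only on a set of initial positions of measure exponentially small in $N^2$. It therefore applies to every initial distribution with entropy $o(N^2)$. Propagation of chaos for the gas of positive and negative vortices follows. This last step uses the passage from empirical measures to marginals described in [F. Golse, C. Mouhot, V. Ricci, Kinet. Relat. Models \textit{6} (2013), 919--943].
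\end{abstract}

\maketitle

\section*{Introduction}

An ideal incompressible fluid in two space dimensions is governed by the Euler equation for its vorticity,
\begin{equation}\label{Euler}
\d_t\om+\Div(u\om)=0\,,\qquad u=\grad^\perp(-\Delta)^{-1}\om\,,\qquad\grad^\perp:=(\d_2,-\d_1)\,.
\end{equation}
Its particle counterpart is the system of $N$ point vortices with circulations $a_i/N$, which in the plane reads
$$
\dot x_i=-\frac1{2\pi N}\sum_{j\not=i}a_j(\grad^\perp\ln|\cdot|)(x_i-x_j)\,,\qquad i=1,\ldots,N\,.
$$
The mean field problem is to decide whether the empirical vorticity $\frac1N\sum_ia_i\delta_{x_i(t)}$ converges to $\om(t)$ as $N\to\infty$.

For identical vortices and in the absence of walls, the answer is known. The modulated energy method of Duerinckx and Serfaty \cite{Due,Ser} gives convergence with a rate, and Rosenzweig \cite{Ros} extended it to bounded vorticity; see the survey \cite{RosSurvey}, and \cite{JW,BDJ} for other methods. Duality arguments have lately led to comparable progress on second order systems \cite{DJ,NN}.

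However, the vorticity of most flows changes sign, and that of a nonconstant periodic flow always does. Much less is known in this case. Goodman, Hou and Lowengrub \cite{GHL} treat smooth solutions with vortices placed initially on a lattice. Schochet \cite{Sch} uses compactness and a random choice of the initial positions to obtain weak solutions along subsequences. Hauray \cite{Hau} treats kernels less singular than the Biot-Savart kernel. Both signs are allowed in \cite{FHM,Wyn}, where the vortices are driven by Brownian motions and the limit is the Navier-Stokes equation. To our knowledge, no analogue of the theorems in \cite{Ser,Ros} was available for inviscid vortices of both signs, or in the presence of a wall.

The obstruction is that the modulated energy is no longer bounded below. Two nearby vortices of opposite signs have a large negative energy, and so does a vortex close to a wall. This negative energy can conceal a macroscopic error.

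As in the work of Golse, Mouhot and Ricci \cite{GMR}, an estimate on empirical measures, proved along each trajectory, can be integrated against the solution of the Liouville equation, and then controls the $N$-particle distribution and its marginals. In \cite{GMR} that estimate is Dobrushin's inequality \cite{Dob} for Lipschitz kernels. Here we only have an estimate with a defect, which involves the logarithms of the distances between neighbouring vortices (Theorem \ref{T-Path}). We do not control this defect along individual trajectories. It is the integration that removes it, because the flow preserves volume and configurations with a large defect occupy very little of it (Theorem \ref{T-Liouv}). In the plane one must also bound the volume that the vortices can reach.

This gives our main result, Theorem \ref{T-Main}. The mean field limit for independent vortices (Corollary \ref{C-Indep}) and the propagation of chaos (Theorem \ref{T-Chaos}) follow from it. The questions left open are listed at the end of section \ref{S-Chaos}.

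\section{Point Vortices and the Euler Equation}

Throughout the paper, $D$ is one of the following:

\smallskip
\noindent
(T) the torus $\bR^2/\bZ^2$;

\noindent
(B) a bounded, simply connected open subset of $\bR^2$ with smooth boundary;

\noindent
(P) the plane $\bR^2$.

\smallskip
Let $G(x,y)$ be the Green function of $-\Delta$. In case (T) it has zero mean and $-\Delta_xG=\delta_y-1$; in case (B) it vanishes on $\d D$; in case (P) it is $-\frac1{2\pi}\ln|x-y|$. We write $Gw:=\int G(\cdot,y)w(y)dy$, and we set, near the diagonal,
$$
h(x,y):=G(x,y)+\tfrac1{2\pi}\ln|x-y|\,,\qquad\gamma(x):=h(x,x)\,.
$$
The function $h$ is smooth and symmetric. The function $\gamma$ is constant in cases (T) and (P), and bounded above in case (B) by the maximum principle. In (\ref{Euler}) it is understood that $u=\grad^\perp G\om$.

Fix $T,M>0$. Let $N\ge3$ and let $a_1,\ldots,a_N$ be real numbers with $0<|a_i|\le M$. For a configuration $X=(x_1,\ldots,x_N)$ of distinct points of $D$, the stream function seen by the $i$th vortex is
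$$
\phi_i(x):=\frac1N\sum_{j\not=i}a_jG(x,x_j)+\frac{a_i}Nh(x,x_i)\,,
$$
and the point vortex system is
\begin{equation}\label{NODE}
\dot x_i=\grad^\perp\phi_i(x_i)\,,\qquad i=1,\ldots,N\,.
\end{equation}
Its flow is denoted by $T^N_t$. The energy
$$
H(X):=\frac1{N^2}\sum_{i\not=j}a_ia_jG(x_i,x_j)+\frac1{N^2}\sum_ia_i^2\gamma(x_i)
$$
satisfies $\grad_{x_i}H=\frac{2a_i}N\grad\phi_i(x_i)$. Hence $H$ is conserved and the vector field in (\ref{NODE}) is divergence free. The empirical vorticity is
$$
\om_X:=\frac1N\sum_{i=1}^Na_i\delta_{x_i}\,.
$$

Set $D_0:=D$ in cases (T) and (B), and let $D_0$ be a fixed disc $B(0,R)$ in case (P). The initial positions are taken in $D_0$, and the initial vorticity $\om^{in}$ vanishes outside $D_0$ and satisfies $\|\om^{in}\|_{L^\infty}\le M$. Unless otherwise stated, constants depend only on $D,D_0,T$ and $M$.

We shall use the following classical facts.

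\begin{proposition}\label{P-Class}
(a) (Yudovich \cite{Yud}; see also \cite{MP}.) Equation (\ref{Euler}) has a unique solution $\om$ with initial data $\om^{in}$ that is bounded in $L^1\cap L^\infty(D)$. The velocity $u$ is bounded and continuous, and $\om(t)$ is the image of $\om^{in}$ under the flow of $u$, which is an area preserving homeomorphism of $D$.

\noindent
(b) (\cite{DP} in case (T), \cite{Don} in case (B), chapter 4 of \cite{MP} in case (P).) In case (P), assume that $\sum_{i\in I}a_i\not=0$ for every nonempty $I\subset\{1,\ldots,N\}$. Then (\ref{NODE}) has a global solution for almost every initial configuration.

\noindent
(c) (\cite{Yud,GT}.) One has $|\grad_yG(x,y)|\le C/|x-y|$. If $w$ vanishes outside a fixed bounded set, then
$$
\|\grad^2Gw\|_{L^q}\le Cq\|w\|_{L^\infty}\quad(2\le q<\infty)\,,\qquad\|\grad^2Gw\|_{C^{1/2}}\le C\|w\|_{C^1(\overline D)}\,.
$$
\end{proposition}

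In case (P), we fix a disc $D_1\supset D_0$ containing the $1$-neighbourhood of the support of $\om(t)$ for all $t\in[0,T]$. In the other cases $D_1:=D$.

\section{Empirical Vorticity and Modulated Energy}

The measure $\om_X$ has infinite kinetic energy. As in \cite{LSZ,Ser}, we spread each vortex over a disc whose radius is limited by the distance to its nearest neighbour. Set
$$
r_i:=\min\left(\frac1N\,,\ \tfrac12\min_{j\not=i}|x_i-x_j|\,,\ \tfrac12\Dist(x_i,\d D)\right)\,,
$$
where the last entry is omitted if $\d D$ is empty. The open discs $B_i:=B(x_i,r_i)$ are disjoint and contained in $D$. Let $\sigma_i$ be the uniform probability density on $B_i$, and define
\begin{equation}\label{DefS}
\tilde\om_X:=\frac1N\sum_{i=1}^Na_i\sigma_i\,,\qquad S(X):=\sum_{i=1}^N\ln\frac1{r_i}\ge N\,.
\end{equation}

We write $\|\nu\|_*:=\|\grad G\nu\|_{L^2(D)}$. For $\nu$ bounded with bounded support, one has $\|\nu\|_*^2=\la\nu,G\nu\ra$, provided that $\nu$ has integral zero in case (P). To meet this condition, let
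$$
c_N:=\frac1N\sum_{i=1}^Na_i-\int_D\om^{in}dx\,.
$$
Fix a probability density $\chi\in C^\infty_c(D_0)$ and set $d_N:=|c_N|$ in case (P). In cases (T) and (B), set $\chi:=0$ and $d_N:=0$. The error along a solution $X(t)$ of (\ref{NODE}) is measured by
$$
\cE_N(t):=\min\left(1\,,\ \|\tilde\om_{X(t)}-\om(t)-c_N\chi\|_*^2\right)\,.
$$
It controls weak convergence. Indeed, integrating by parts and using $r_i\le1/N$, one finds for each $\zeta\in C^1_c(D)$ that
\begin{equation}\label{Weak}
|\la\om_{X(t)}-\om(t),\zeta\ra|\le C_\zeta\left(\cE_N(t)^{1/2}+|c_N|+1/N\right)\,.
\end{equation}

The next theorem is our substitute for Dobrushin's inequality.

\begin{theorem}\label{T-Path}
(a) \textbf{Bounded vorticity.} There exist $C,p\ge1$ and, for each $t\in[0,T]$, a probability measure $m_t$ on $[0,T]$, such that every solution $X$ of (\ref{NODE}) on $[0,T]$ satisfies
\begin{equation}\label{Path}
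\cE_N(t)^p\le C\left(\cE_N(0)+d_N+\frac1{N^2}\int_{[0,T]}S(X(\tau))m_t(d\tau)\right)\,.
\end{equation}

\noindent
(b) \textbf{Lipschitz velocity.} If $\grad u\in L^\infty([0,T]\times D)$, one can take $p=1$, with $C$ depending also on $\|\grad u\|_{L^\infty}$.
\end{theorem}

The proof uses two lemmas on the modulated energy
$$
F(X,w):=H(X)-2\la\om_X,Gw\ra+\la w,Gw\ra\,.
$$
In both of them, $w$ is a bounded function vanishing outside $D_1$, with $\int w\,dx=\frac1N\sum_ia_i$ in case (P), and the constants may depend on $\|w\|_{L^\infty}$. By Proposition \ref{P-Class} (c), one has $\|\grad Gw\|_{L^\infty}\le C$.

\begin{lemma}\label{L-Energy}
For each configuration $X$,
$$
-\frac CN\le\|\tilde\om_X-w\|_*^2-F(X,w)\le C\frac{S(X)}{N^2}\,.
$$
\end{lemma}

\begin{proof}
Define
$$
f_i(y):=\frac1{2\pi}\ln\frac{|y-x_i|}{r_i}+\frac1{4\pi}\left(1-\frac{|y-x_i|^2}{r_i^2}\right)\ \hbox{ on }B_i\,,\qquad f_i:=0\ \hbox{ elsewhere.}
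$$
Both $f_i$ and its gradient vanish on $\d B_i$, and
$$
-\Delta f_i=\sigma_i-\delta_{x_i}\,,\qquad\int f_i\,dy=-\tfrac18r_i^2\,,\qquad\int|\grad f_i|dy\le r_i\,.
$$
With $\beta:=1$ in case (T) and $\beta:=0$ otherwise, it follows that
\begin{equation}\label{Newton}
G\sigma_i=G(\cdot,x_i)+f_i+\tfrac18\beta r_i^2\,.
\end{equation}
Since $\la\sigma_j,G(\cdot,x_i)\ra=G\sigma_j(x_i)$ and the discs are disjoint, two applications of (\ref{Newton}) give
$$
\begin{aligned}
\la\sigma_j,G\sigma_i\ra&=G(x_i,x_j)+\tfrac18\beta(r_i^2+r_j^2)\,,\qquad i\not=j\,,
\\
\la\sigma_i,G\sigma_i\ra&=\gamma(x_i)+\frac1{2\pi}\ln\frac1{r_i}+\frac1{8\pi}+\tfrac14\beta r_i^2\,.
\end{aligned}
$$
Moreover $|\la\sigma_i,Gw\ra-Gw(x_i)|\le Cr_i$. Expanding the square, we obtain
$$
\|\tilde\om_X-w\|_*^2=F(X,w)+\frac1{2\pi N^2}\sum_ia_i^2\ln\frac1{r_i}+O(1/N)\,,
$$
and we conclude by (\ref{DefS}).
\end{proof}

The second lemma is a form of the commutator estimate of \cite{Due,Ser}. It is stated for approximate solutions of (\ref{Euler}), and it does not use the signs of the $a_i$.

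\begin{lemma}\label{L-Gronwall}
Let $w(t)$ and the vector field $J(t)$ be bounded on $[0,T]\times D$, vanish outside $D_1$, be weak-$*$ continuous in $t$, and satisfy $\d_tw+\Div J=0$ in $D$. Set $v:=\grad^\perp Gw$, and assume that
$$
\|\grad v\|_{L^\infty}\le\Lambda\,,\qquad\|J-vw\|_{L^\infty}\le b\,,
$$
with $\Lambda\ge1$. Let $X$ be a solution of (\ref{NODE}), and set
$$
E(t):=\|\tilde\om_{X(t)}-w(t)\|_*^2\,,\qquad s(t):=S(X(t))/N^2\,.
$$
Then, for $0\le t_0\le t_1\le T$,
$$
E(t_1)\le Ce^{3\Lambda(t_1-t_0)}\left(E(t_0)+b+s(t_1)+\Lambda\int_{t_0}^{t_1}s(\tau)d\tau\right)\,.
$$
\end{lemma}

\begin{proof}
Write $\psi:=Gw$ and $F(t):=F(X(t),w(t))$. The continuity equation shows that $\psi$ is of class $C^1$ in $(t,x)$, with
$$
\d_t\psi(x)=\int\grad_yG(x,y)\cdot J(y)dy\,,\qquad\frac d{dt}\la w,\psi\ra=2\int J\cdot\grad\psi\,dy\,.
$$
The energy $H$ is conserved, and $\dot x_i\cdot\grad\psi(x_i)=-v(x_i)\cdot\grad\phi_i(x_i)$. Replacing $J$ with $vw$ in the two integrals above costs $O(b)$, by Proposition \ref{P-Class} (c). Since $v\cdot\grad\psi=0$, we find that
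\begin{equation}\label{dF}
\frac{dF}{dt}=\frac2N\sum_ia_i\left(v(x_i)\cdot\grad\phi_i(x_i)-\int w\,v\cdot\grad_yG(x_i,y)dy\right)+O(b)\,.
\end{equation}

Now fix $t$, and set $\nu:=\tilde\om_X-w$, $\phi:=G\tilde\om_X$ and $\Phi:=G\nu=\phi-\psi$. We compare (\ref{dF}) with $2Q$, where
\begin{equation}\label{DefQ}
Q:=\int\nu\,v\cdot\grad\Phi\,dy=\frac1N\sum_ia_i\left(\la\sigma_i,v\cdot\grad\phi\ra-\int w\,v\cdot\grad G\sigma_i\,dy\right)\,.
\end{equation}
(The second equality uses again $v\cdot\grad\psi=0$.) Since $\Div v=0$,
$$
Q=-\int\Delta\Phi\,v\cdot\grad\Phi\,dy=\int\grad\Phi\cdot(\grad v)\grad\Phi\,dy\,,
\qquad\hbox{so that }|Q|\le\Lambda E\,.
$$
In case (T), the mean of $\nu$ does not contribute because $\int v\cdot\grad\Phi\,dy=0$. In case (B), there are no boundary terms because $v$ is tangent and $\grad\Phi$ is normal to $\d D$. In case (P), there are none because $\grad\Phi=O(|y|^{-2})$ at infinity.

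By (\ref{Newton}), the integrals involving $w$ in (\ref{dF}) and (\ref{DefQ}) differ by $\int w\,v\cdot\grad f_i\,dy=O(1/N)$. Next, on $B_i$, the function $\phi-\phi_i$ is smooth and radial about $x_i$, while $\grad\phi_i$ is harmonic. Hence $\la\sigma_i,\grad\phi\ra=\grad\phi_i(x_i)$, and
$$
\begin{aligned}
|\la\sigma_i,v\cdot\grad\phi\ra-v(x_i)\cdot\grad\phi_i(x_i)|&=|\la\sigma_i,(v-v(x_i))\cdot\grad\phi\ra|
\\
&\le\Lambda r_i\la\sigma_i,|\grad\Phi|+|\grad\psi|\ra
\\
&\le\Lambda\left(\|\grad\Phi\|_{L^2(B_i)}+C/N\right)\,.
\end{aligned}
$$
The discs being disjoint,
$$
\frac2N\sum_i|a_i|\,\|\grad\Phi\|_{L^2(B_i)}\le2M\sqrt{E/N}\le E+M^2/N\,.
$$
Gathering these estimates, and using Lemma \ref{L-Energy} and the bound $1/N\le s$, we arrive at
$$
\frac{dF}{dt}\le3\Lambda E+C\left(\frac\Lambda N+b\right)\le3\Lambda F+C(\Lambda s+b)\,.
$$
Integrate this inequality from $t_0$ to $t_1$. The conclusion follows since, by Lemma \ref{L-Energy}, $F(t_0)\le E(t_0)+C/N$ and $E(t_1)\le F(t_1)+Cs(t_1)$.
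\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Path}]
For statement (b), apply Lemma \ref{L-Gronwall} to $w:=\om+c_N\chi$ and $J:=u\om$. One can take $b=Cd_N$ and $\Lambda=\|\grad u\|_{L^\infty}+C$. This gives (\ref{Path}) with $p=1$ and $m_t=\frac12(\delta_t+d\tau/T)$.

For statement (a), we regularize at a scale determined by the error, in the spirit of \cite{Ros}. For $0<\eps\le\frac12$, Lemma \ref{L-Moll} in the appendix provides $w$ and $J$ for which one can take
$$
\Lambda=C_0\ln(1/\eps)\,,\qquad b=C(\eps^{1/3}+d_N)\,,
$$
and such that $\|w-\om-c_N\chi\|_*\le C\eps$. Let $0\le t_1-t_0\le1/(36C_0)$, and set
$$
A:=\cE_N(t_0)+d_N+s(t_1)+\int_0^Ts(\tau)d\tau>0\,.
$$
If $A\le\frac12$, choose $\eps:=A^3$. Then $E(t_0)\le CA$ and $e^{3\Lambda(t_1-t_0)}\le A^{-1/4}$, so that Lemma \ref{L-Gronwall} gives $\cE_N(t_1)\le CA^{3/4}\ln(1/A)$. In particular
\begin{equation}\label{Step}
\cE_N(t_1)\le CA^{1/2}\,.
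\end{equation}
If $A>\frac12$, then (\ref{Step}) holds because $\cE_N\le1$.

Let $n:=\lceil36C_0T\rceil$ and $\tau_k:=kt/n$, and set
$$
A_*:=\cE_N(0)+d_N+\sum_{k=1}^ns(\tau_k)+\int_0^Ts(\tau)d\tau\,.
$$
By (\ref{Step}), one has $\cE_N(\tau_k)\le C(\cE_N(\tau_{k-1})+A_*)^{1/2}$. If $A_*\le1$, induction on $k$ shows that $\cE_N(t)^{2^n}\le CA_*$, and this inequality is obvious if $A_*>1$. This is (\ref{Path}), with $p=2^n$ and $m_t=\frac1{2n}\sum_{k=1}^n\delta_{\tau_k}+d\tau/(2T)$.
\end{proof}

\section{Liouville's Theorem and Close Encounters}

We now estimate the last term in (\ref{Path}) on average. Let $\lambda_N$ be the normalized Lebesgue measure on $D_0^N$.

In the plane, a neutral pair of vortices can travel arbitrarily far in a given time. We need a quantitative form of the assumption in Proposition \ref{P-Class} (b). For $0<\eta\le1$, we say that the circulations are \emph{$\eta$-nonresonant} if
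\begin{equation}\label{NR}
\Big|\sum_{i\in I}a_i\Big|\ge\eta^{\#I}\quad\hbox{ for each nonempty }I\subset\{1,\ldots,N\}\,.
\end{equation}
This condition is generic. If the $a_i$ are independent with densities bounded by $K$, then each of these sums has a density bounded by $K$. For $\eta\le1/N$, condition (\ref{NR}) therefore fails with probability at most
\begin{equation}\label{Generic}
2K\left((1+\eta)^N-1\right)\le4KN\eta\,.
\end{equation}

\begin{theorem}\label{T-Liouv}
For $t\in[0,T]$, let
$$
Z_N(t):=\int_{D_0^N}\exp\left(\tfrac14S(T^N_tX)\right)\lambda_N(dX)\,.
$$
(a) \textbf{Finite area.} In cases (T) and (B), one has $\ln Z_N(t)\le CN\ln N$.

\noindent
(b) \textbf{The plane.} In case (P), if the circulations are $\eta$-nonresonant, then
$$
\ln Z_N(t)\le CN\ln N\,\ln(e/\eta)\,.
$$
\end{theorem}

We begin with a static estimate. Sharper bounds of this kind are known for the two-component plasma \cite{LSZ}, but a crude one suffices here.

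\begin{lemma}\label{L-Static}
Let each of the sets $U_1,\ldots,U_N$ be either $D_0$ or, in case (P), a unit square. Then
$$
\int_{U_1\times\ldots\times U_N}e^{S(X)/4}dX\le(CN)^N\,.
$$
\end{lemma}

\begin{proof}
Define $r_i^-$ and $r_i^+$ in the same way as $r_i$, using only the indices $j<i$ and $j>i$ respectively. Both are at most $1$, so that $r_i=\min(r_i^-,r_i^+)\ge r_i^-r_i^+$. By the Cauchy-Schwarz inequality, it suffices to bound the integrals of $\prod_i(r_i^\pm)^{-1/2}$. Now
$$
(r_i^-)^{-1/2}\le N^{1/2}+\sum_{j<i}\left(\frac2{|x_i-x_j|}\right)^{1/2}+\left(\frac2{\Dist(x_i,\d D)}\right)^{1/2}\,.
$$
The integral of the right hand side over $x_i\in U_i$ is at most $CN$, uniformly in $x_1,\ldots,x_{i-1}$. Integrate successively in $x_N,\ldots,x_1$. For $r_i^+$, use the opposite order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Liouv}]
The map $T^N_t$ is defined almost everywhere and is one-to-one, with Jacobian $1$. Statement (a) follows from Lemma \ref{L-Static}.

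For statement (b), it is enough to cover $T^N_t(D_0^N)$ by at most
\begin{equation}\label{Count}
(CN)^{3N}\eta^{-N(1+\ln N)}
\end{equation}
products of unit squares, and to apply Lemma \ref{L-Static} to each of them.

We use the classical symmetrization of the weak vorticity formulation (see \cite{Sch}). The kernel $k(x):=-\frac1{2\pi}\grad^\perp\ln|x|$ is odd. Hence, for $\zeta\in C^2_c(\bR^2)$,
\begin{equation}\label{Sym}
\begin{aligned}
\Big|\frac d{dt}\sum_ia_i\zeta(x_i)\Big|&=\frac1{2N}\Big|\sum_{i\not=j}a_ia_jk(x_i-x_j)\cdot(\grad\zeta(x_i)-\grad\zeta(x_j))\Big|
\\
&\le CN\|\grad^2\zeta\|_{L^\infty}\,.
\end{aligned}
\end{equation}

Let $(y_1,\ldots,y_N)=T^N_tX$ with $X\in D_0^N$, and set $y_0:=0$. Choose a spanning tree of minimal total length on $y_0,\ldots,y_N$, and let $\ell_1\ge\ldots\ge\ell_N$ be the lengths of its edges. Removing the $n$ longest edges leaves $n+1$ components. These are at distance at least $\ell_n$ from one another, since otherwise an exchange of edges would shorten the tree. Among the $n$ components not containing $y_0$, one has at most $N/n$ vertices. Let $I$ be its set of indices.

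Suppose that $\ell_n>2R$. Mollify at scale $\ell_n/4$ the indicator function of the $\ell_n/4$-neighbourhood of $\{y_i\,:\,i\in I\}$. The resulting function $\zeta$ equals $1$ at $y_i$ for $i\in I$, vanishes at the other $y_j$ and on $D_0$, and satisfies $\|\grad^2\zeta\|_{L^\infty}\le C/\ell_n^2$. Integrating (\ref{Sym}) over $[0,t]$ and using (\ref{NR}), we get
$$
\eta^{N/n}\le\Big|\sum_{i\in I}a_i\Big|\le\frac{CN}{\ell_n^2}\,.
$$
Thus, in all cases,
\begin{equation}\label{Edge}
\ell_n^2\le CN\eta^{-N/n}\,,\qquad n=1,\ldots,N\,.
\end{equation}

Tile the plane by unit squares. There are $(N+1)^{N-1}$ trees on $\{0,\ldots,N\}$, and $N!$ ways of ranking the edges of each. Given a ranked tree, we locate the points one after the other, starting from $y_0$. By (\ref{Edge}), crossing the edge of rank $n$ leaves at most $CN\eta^{-N/n}$ choices for the square containing the next point. The product of these numbers is bounded by (\ref{Count}), because $\sum_{n\le N}1/n\le1+\ln N$.
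\end{proof}

\section{Stability Uniform in the Number of Vortices}

We can now integrate (\ref{Path}) against the solution $T^N_t\#P_N^{in}$ of the Liouville equation, as is done with Dobrushin's inequality in \cite{GMR}. For a probability measure $P$ on $D_0^N$, set
$$
\Ent(P):=\int\ln\frac{dP}{d\lambda_N}\,dP\,,
$$
with $\Ent(P):=+\infty$ if $P$ has no density. Define
$$
\kappa_N:=\frac{\ln N}N\ \hbox{ in cases (T) and (B)}\,,\qquad\kappa_N:=d_N+\frac{\ln N}N\ln\frac e\eta\ \hbox{ in case (P)}\,.
$$

\begin{theorem}\label{T-Main}
Let $\om$ be the solution of (\ref{Euler}) with bounded initial data $\om^{in}$ as above, and let the circulations have arbitrary signs. In case (P), assume that they are $\eta$-nonresonant. There exist $C,p\ge1$, depending only on $D,D_0,T,M$, such that the following holds for all $N\ge3$ and $t\in[0,T]$.

\smallskip
\noindent
(a) \textbf{Stability outside a small set.} For each $\theta>0$, the inequality
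$$
\cE_N(t)^p\le C(\cE_N(0)+\kappa_N+\theta)
$$
holds for all initial configurations in $D_0^N$ outside a set of $\lambda_N$-measure at most $e^{-\theta N^2}$.

\noindent
(b) \textbf{Stability in the mean.} For each probability measure $P_N^{in}$ on $D_0^N$ with finite entropy,
$$
\int\cE_N(t)^pdP_N^{in}\le C\left(\int\cE_N(0)dP_N^{in}+\kappa_N+\frac{\Ent(P_N^{in})}{N^2}\right)\,.
$$

\noindent
(c) \textbf{Lipschitz velocity.} If $\grad u\in L^\infty([0,T]\times D)$, both statements hold with $p=1$ and with $C$ depending also on $\|\grad u\|_{L^\infty}$.
\end{theorem}

\begin{proof}
Let $W(X):=\frac14\int S(T^N_\tau X)m_t(d\tau)\ge0$. By Jensen's inequality and Theorem \ref{T-Liouv},
$$
\int e^Wd\lambda_N\le\int Z_N(\tau)m_t(d\tau)\le\exp(C_1N^2\kappa_N)\,.
$$
By Markov's inequality, $W\le N^2(C_1\kappa_N+\theta)$ outside a set of measure at most $e^{-\theta N^2}$. On the other hand, the variational formula for the entropy gives
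\begin{equation}\label{Gibbs}
\int WdP_N^{in}\le\Ent(P_N^{in})+\ln\int e^Wd\lambda_N\,.
\end{equation}
Inserting these bounds in Theorem \ref{T-Path} proves all three statements.
\end{proof}

The condition $\Ent(P_N^{in})=o(N^2)$ asks for very little randomness. It is met, for instance, if each vortex is drawn uniformly and independently in its own disc of radius $e^{-\sqrt N}$. The next corollary covers two usual ways of initializing the vortex method. In the first, the pairs $(a_i,x_i)$ are identically distributed. In the second, $D_0$ is divided into $N$ cells of comparable areas, $a_i/N$ is the circulation of the $i$th cell, and $x_i$ is uniform in that cell. In the plane, the circulations must then be slightly randomized.

\begin{corollary}\label{C-Indep}
Let $(a_i,x_i^{in})_{1\le i\le N}$ be independent random variables with $0<|a_i|\le M$ and $x_i^{in}\in D_0$, such that $\mathbf E\,\om_{X^{in}}=\om^{in}$. Assume that, given $a_i$, the point $x_i^{in}$ has a density bounded by $N^M$. In case (P), assume also that each $a_i$ has a density bounded by $N$. Then
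$$
\sup_{0\le t\le T}\mathbf E\,\cE_N(t)^p\le
\begin{cases}C\ln N/N&\hbox{ in cases (T) and (B),}\\ C/\sqrt N&\hbox{ in case (P).}\end{cases}
$$
In particular $\la\om_{X(t)},\zeta\ra\to\la\om(t),\zeta\ra$ in probability, for all $t\in[0,T]$ and $\zeta\in C^1_c(D)$.
\end{corollary}

\begin{proof}
By independence, $\mathbf E|c_N|\le M/\sqrt N$. Given the circulations, the law of $X^{in}$ has entropy at most $CN\ln N$. By Lemma \ref{L-Static} and (\ref{Gibbs}) with $S/4$ in place of $W$, one has $\mathbf E\,S(X^{in})\le CN\ln N$.

Let $\nu_i:=\mathbf E(a_i\delta_{x_i^{in}})$, so that $\om^{in}=\frac1N\sum_i\nu_i$. Using independence again,
$$
\mathbf E\,F(X^{in},\om^{in})=\frac1{N^2}\sum_i\left(\mathbf E\,a_i^2\gamma(x_i^{in})-\la\nu_i,G\nu_i\ra\right)\le C\frac{\ln N}N\,.
$$
Indeed $\gamma$ is bounded above, while $|\nu_i|$ has mass at most $M$ and density at most $MN^M$ on $D_0$, which implies that $|\la\nu_i,G\nu_i\ra|\le C\ln N$. Replacing $\om^{in}$ with $\om^{in}+c_N\chi$ changes $F$ by at most $Cd_N$. By Lemma \ref{L-Energy},
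$$
\mathbf E\,\cE_N(0)\le C\left(\frac{\ln N}N+\mathbf E\,d_N\right)\,.
$$

Apply Theorem \ref{T-Main} (b) conditionally on the circulations. In case (P), take $\eta=N^{-3}$. By (\ref{Generic}), condition (\ref{NR}) fails with probability at most $4/N$. On that event the dynamics is still almost surely global, and we use $\cE_N\le1$. The last assertion follows from (\ref{Weak}).
\end{proof}

\section{Marginals and Propagation of Chaos}\label{S-Chaos}

The empirical vorticity records only the difference between the distributions of positive and negative vortices. For the natural sampling of $\om^{in}$, this difference determines both.

After rescaling time and vorticity, we may assume that $\|\om^{in}\|_{L^1}=1$. With $\om_\pm$ the positive and negative parts of $\om$, define a probability measure on $\bR\times D$ by
$$
f(t):=\delta_{1}\otimes\om_+(t)+\delta_{-1}\otimes\om_-(t)\,.
$$
In cases (T) and (B), let the $(a_i,x_i^{in})$ be independent with law $f(0)$. In case (P), draw them in the same way, and then multiply each $a_i$ by an independent factor uniformly distributed in $[1-\frac1N,1+\frac1N]$. Let $P_{N:m}(t)$ be the joint law of $(a_i,x_i(t))_{1\le i\le m}$.

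\begin{theorem}\label{T-Chaos}
For each $t\ge0$ and each $m\ge1$, one has $P_{N:m}(t)\to f(t)^{\otimes m}$ weakly as $N\to\infty$.
\end{theorem}

\begin{proof}
Set
$$
\mu_N:=\frac1N\sum_i\delta_{(a_i,x_i(t))}\,,\qquad\mu_N^\pm:=\frac1N\sum_{\pm a_i>0}\delta_{x_i(t)}\,.
$$
Corollary \ref{C-Indep} applies for $M$ and $T$ large enough, and $\om_{X(t)}-(\mu_N^+-\mu_N^-)$ has total variation at most $1/N$. Hence every subsequence has a further subsequence along which, almost surely, $\mu_N^+-\mu_N^-\to\om(t)$ vaguely in $D$.

Let $(\mu^+,\mu^-)$ be a vague limit point of $(\mu_N^+,\mu_N^-)$ along that subsequence. Since $\mu^+-\mu^-=\om(t)$, one has $\mu^\pm\ge\om_\pm(t)$. On the other hand,
$$
\mu^+(D)+\mu^-(D)\le1=\|\om(t)\|_{L^1}
$$
by Proposition \ref{P-Class} (a). Therefore $\mu^\pm=\om_\pm(t)$, and no mass is lost in the limit. Thus $\mu_N\to f(t)$ weakly, in probability, and consequently $\mathbf E\,\mu_N^{\otimes m}\to f(t)^{\otimes m}$ weakly.

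The law of $(a_i,x_i(t))_{1\le i\le N}$ is symmetric. By the combinatorial identity in Theorem 3.1 (a) of \cite{GMR}, which uses only this symmetry,
$$
\mathbf E\,\mu_N^{\otimes m}=\frac{N!}{(N-m)!N^m}P_{N:m}(t)+R_{N,m}\,,
$$
where $R_{N,m}$ is a positive measure of mass at most $m(m-1)/(2N)$. The conclusion follows.
\end{proof}

We close by comparing these results with the theorems for identical vortices in \cite{Ser,Ros}, and by stating what we have not proved.

The estimates in \cite{Ser,Ros} hold for every initial configuration. Theorem \ref{T-Main} allows arbitrary signs and walls, at the price of an exceptional set. We do not know whether that set can be removed.

On the torus and in bounded domains, there is no condition on the circulations beyond $0<|a_i|\le M$. In the plane, condition (\ref{NR}) excludes circulations exactly equal to $\pm1$. In that case tight neutral pairs might carry negative energy to infinity, and our argument does not rule this out.

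Finally, Corollary \ref{C-Indep} gives the convergence of the vorticity even when the two species are initially mixed. Theorem \ref{T-Chaos} identifies the limit of each species only when they are sampled from $\om_+^{in}$ and $\om_-^{in}$.

\section{Appendix: Regularization of Yudovich Solutions}

We give here the approximation used in the proof of Theorem \ref{T-Path} (a). Let $\rho_\eps$ be a standard even mollifier supported in $B(0,\eps)$. In case (B), the functions $\om$ and $u\om$ are extended by zero before convolution, and the results are restricted to $D$.

\begin{lemma}\label{L-Moll}
For $0<\eps\le\frac12$, set $w:=\rho_\eps*\om+c_N\chi$, $J:=\rho_\eps*(u\om)$ and $v:=\grad^\perp Gw$. Then $\|w\|_{L^\infty}\le C$ and $\|\rho_\eps*\om-\om\|_*\le C\eps$, and the assumptions of Lemma \ref{L-Gronwall} hold with
$$
\Lambda=C_0\ln(1/\eps)\,,\qquad b=C(\eps^{1/3}+d_N)\,.
$$
\end{lemma}

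\begin{proof}
Since $\om$ is transported by a flow preserving $D$, it is weak-$*$ continuous in time, and in case (B) its extension by zero solves the continuity equation in all of $\bR^2$. Therefore $\d_tw+\Div J=0$. The conditions on the size, the support and the integral of $w$ are immediate.

Let $\zeta:=G(\rho_\eps*\om-\om)$, extended by zero in case (B). Then
$$
\|\grad\zeta\|_{L^2}^2=\la\om,\rho_\eps*\zeta-\zeta\ra\le\eps\|\om\|_{L^2}\|\grad\zeta\|_{L^2}\,,
$$
so that $\|\grad\zeta\|_{L^2}\le C\eps$.

For $x\in D$ and $0<r\le1$, the set $D\cap B(x,r)$ has area at least $r^2/C$. Averaging over this set gives
\begin{equation}\label{Interp}
\|g\|_{L^\infty}\le r^{1/2}[g]_{C^{1/2}}+Cr^{-2/q}\|g\|_{L^q}\,,\qquad q\ge2\,.
\end{equation}
By Proposition \ref{P-Class} (c) with $q=4$ and Morrey's inequality, $u$ and $\grad\zeta$ are bounded in $C^{1/2}$. Applying (\ref{Interp}) to $g=\grad\zeta$ with $q=2$ and $r=\eps^{2/3}$ shows that $\|\grad\zeta\|_{L^\infty}\le C\eps^{1/3}$. Hence
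$$
\|v-u\|_{L^\infty}\le C(\eps^{1/3}+d_N)\,.
$$
Moreover, for $y\in D$,
$$
|J(y)-u(y)(\rho_\eps*\om)(y)|=\Big|\int_D(u(z)-u(y))\om(z)\rho_\eps(y-z)dz\Big|\le C\eps^{1/2}\,.
$$
These two inequalities give the bound on $J-vw$.

Finally, Proposition \ref{P-Class} (c) implies that $\|\grad v\|_{L^q}\le Cq$ and $[\grad v]_{C^{1/2}}\le C/\eps$. Applying (\ref{Interp}) to $g=\grad v$ with $r=\eps^2$ and $q=2+\ln(1/\eps)$, we obtain $\|\grad v\|_{L^\infty}\le C_0\ln(1/\eps)$. We take $C_0\ge2$, so that $\Lambda\ge1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDJ}
D. Bresch, M. Duerinckx, P.-E. Jabin,
\textit{A duality method for mean-field limits with singular interactions}, arXiv:2402.04695.

\bibitem{Dob}
R.L. Dobrushin,
\textit{Vlasov equations}, Funct. Anal. Appl. \textbf{13} (1979), 115--123.

\bibitem{Don}
M. Donati,
\textit{Two-dimensional point vortex dynamics in bounded domains: global existence for almost every initial data}, SIAM J. Math. Anal. \textbf{54} (2022), 79--113.

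\bibitem{Due}
M. Duerinckx,
\textit{Mean-field limits for some Riesz interaction gradient flows}, SIAM J. Math. Anal. \textbf{48} (2016), 2269--2300.

\bibitem{DJ}
M. Duerinckx, P.-E. Jabin,
\textit{A duality method for mean-field limits with singular interactions: The 2D Vlasov-Poisson equation and fluctuations}, arXiv:2608.04104.

\bibitem{DP}
D. D\"urr, M. Pulvirenti,
\textit{On the vortex flow in bounded domains}, Comm. Math. Phys. \textbf{85} (1982), 265--273.

\bibitem{FHM}
N. Fournier, M. Hauray, S. Mischler,
\textit{Propagation of chaos for the 2D viscous vortex model}, J. Eur. Math. Soc. \textbf{16} (2014), 1423--1466.

\bibitem{GT}
D. Gilbarg, N.S. Trudinger,
\textit{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GMR}
F. Golse, C. Mouhot, V. Ricci,
\textit{Empirical measures and Vlasov hierarchies}, Kinet. Relat. Models \textbf{6} (2013), 919--943.

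\bibitem{GHL}
J. Goodman, T.Y. Hou, J. Lowengrub,
\textit{Convergence of the point vortex method for the 2-D Euler equations}, Comm. Pure Appl. Math. \textbf{43} (1990), 415--430.

\bibitem{Hau}
M. Hauray,
\textit{Wasserstein distances for vortices approximation of Euler-type equations}, Math. Models Methods Appl. Sci. \textbf{19} (2009), 1357--1384.

\bibitem{JW}
P.-E. Jabin, Z. Wang,
\textit{Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels}, Invent. Math. \textbf{214} (2018), 523--591.

\bibitem{LSZ}
T. Lebl\'e, S. Serfaty, O. Zeitouni,
\textit{Large deviations for the two-dimensional two-component plasma}, Comm. Math. Phys. \textbf{350} (2017), 301--360.

\bibitem{MP}
C. Marchioro, M. Pulvirenti,
\textit{Mathematical Theory of Incompressible Nonviscous Fluids}, Springer, 1994.

\bibitem{NN}
P.T. Nam, T.T. Nguyen,
\textit{Propagation of chaos with singular potentials: A weighted duality approach}, arXiv:2611.25687.

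\bibitem{Ros}
M. Rosenzweig,
\textit{Mean-field convergence of point vortices to the incompressible Euler equation with vorticity in $L^\infty$}, Arch. Ration. Mech. Anal. \textbf{243} (2022), 1361--1431.

\bibitem{RosSurvey}
M. Rosenzweig,
\textit{Commutators, mean-field, and supercritical mean-field limits for Coulomb/Riesz gases}, arXiv:2603.02169.

\bibitem{Sch}
S. Schochet,
\textit{The point-vortex method for periodic weak solutions of the 2-D Euler equations}, Comm. Pure Appl. Math. \textbf{49} (1996), 911--965.

\bibitem{Ser}
S. Serfaty,
\textit{Mean field limit for Coulomb-type flows} (appendix with M. Duerinckx), Duke Math. J. \textbf{169} (2020), 2887--2935.

\bibitem{Wyn}
D. Wynter,
\textit{Quantitative propagation of chaos for the mixed-sign viscous vortex model on the torus}, preprint, 2021.

\bibitem{Yud}
V.I. Yudovich,
\textit{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. i Mat. Fiz. \textbf{3} (1963), 1032--1066.

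\end{thebibliography}

\end{document}
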